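\documentclass[11pt]{article}
\usepackage{amsthm,amsmath,amssymb,geometry}
\usepackage[shortlabels]{enumitem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{problem}[theorem]{Problem}
\newenvironment{poc}{\begin{proof}[Proof of claim]}{\end{proof}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dhom}{\delta_{\mathrm{hom}}}
\newcommand{\cF}{\mathcal F}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}

\title{Homomorphism thresholds:\\ the full spectrum for families and irrational values for graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The homomorphism threshold of a family $\cF$ is the minimum-degree density above which all $\cF$-free graphs map to one finite $\cF$-free graph. We determine which numbers arise in this way: $\alpha\in[0,1)$ is the homomorphism threshold of a finite family if and only if it is the upper limit of a computable sequence of rationals. For a single forbidden graph, we show that $1-1/(r-1-\theta)$ is the threshold of a connected $r$-chromatic graph whenever $\theta\in(0,10^{-6})$ is computable from above and $r$ is large. Hence the threshold of a graph can be algebraic of any degree, transcendental, or non-computable. We also prove that the threshold vanishes only if a bipartite graph is forbidden, which answers a question of Gishboliner, Huang and Liu.
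\end{abstract}

\section{Introduction}

Dense graphs that avoid a fixed subgraph tend to have a short description. The study of the minimum degree at which this begins goes back to Erd\H{o}s and Simonovits~\cite{ES}. When the description is a coloring with boundedly many colors, the answer is known. Allen, B\"ottcher, Griffiths, Kohayakawa and Morris~\cite{ABGKM} proved that the chromatic threshold of a graph $H$ with $\chi(H)=r\ge3$ satisfies
\[
\delta_\chi(H)\in\Bigl\{\frac{r-3}{r-2},\ \frac{2r-5}{2r-3},\ \frac{r-2}{r-1}\Bigr\}.
\]

Thomassen~\cite{Tho} asked for a description that also avoids the forbidden graph. For a nonempty finite family $\cF$ of graphs, each with at least one edge, the \emph{homomorphism threshold} $\dhom(\cF)$ is the infimum of all $\gamma\ge0$ for which some finite $\cF$-free graph $\Gamma$ receives a homomorphism from every $\cF$-free graph $G$ with $\delta(G)\ge\gamma|G|$. We write $\dhom(H)$ when $\cF=\{H\}$.

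\L{}uczak~\cite{Luc} and Goddard and Lyle~\cite{GL} showed that $\dhom(K_r)=\delta_\chi(K_r)$. Letzter and Snyder~\cite{LS} and Ebsen and Schacht~\cite{EbS} showed that $\dhom(\{C_3,C_5,\dots,C_{2k+1}\})=1/(2k+1)$. For a single odd cycle of length at least five the threshold is positive by a theorem of Sankar~\cite{San}; improved bounds are due to Wang, Wang and Xu~\cite{WWX}. Recently, Gishboliner, Huang and Liu~\cite{GHL} began the study of the \emph{spectrum}, the set of all values of $\dhom$. They proved that the thresholds of $r$-chromatic graphs accumulate at $(r-2)/(r-1)$, so there are infinitely many of them; see also the survey~\cite{HL}. To our knowledge, all values found so far are rational.

In this paper we determine the spectrum for finite families, and we show that much of its complexity is already present for single graphs.

\subsection{The spectrum for finite families}

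Call a real number \emph{limsup-computable} if it equals $\limsup_i\alpha_i$ for a computable sequence of rationals $(\alpha_i)$. Put $\chi(\cF):=\min_{H\in\cF}\chi(H)$.

\begin{theorem}\label{thm:families}
A real number is the homomorphism threshold of a finite family if and only if it is limsup-computable and lies in $[0,1)$. Moreover, for $r\ge3$, every limsup-computable number in $\bigl(\frac{r-3}{r-2},\frac{r-2}{r-1}\bigr]$ is the threshold of a finite family $\cF$ of connected graphs with $\chi(\cF)=r$.
\end{theorem}

Thus the only restriction on a threshold in $[0,1)$ is the one imposed by the quantifiers in its definition. All rationals in $[0,1)$ occur, and so do $1/\sqrt2$ and $1/\pi$. There are even thresholds that are not the limit of any computable sequence of rationals, since such limsup-computable numbers exist~\cite{ZW}. The statement is in the spirit of the Hochman--Meyerovitch characterization of entropies of shifts of finite type~\cite{HM}.

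\subsection{Irrational thresholds of single graphs}

A real number is \emph{computable from above} if it is the limit of a decreasing computable sequence of rationals.

\begin{theorem}\label{thm:single}
Let $\theta\in(0,10^{-6})$ be computable from above. For every sufficiently large $r$ there is a connected graph $H$ with $\chi(H)=r$ and
\[
\dhom(H)=1-\frac1{r-1-\theta}.
\]
\end{theorem}

We may take $\theta$ to be a small rational multiple of a real algebraic number, of $\pi$, or of $1-\sum_{i\in I}2^{-i}$, where $I\subseteq\{1,2,\dots\}$ is the halting set. This gives the following.

\begin{corollary}
Every real number field is generated by the homomorphism threshold of a graph. There are graphs with transcendental threshold, and graphs whose threshold is not a computable number.
\end{corollary}

\subsection{The value zero}

Gishboliner, Huang and Liu~\cite[Section~8]{GHL} asked whether every nonbipartite graph has positive homomorphism threshold. The answer is yes.

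\begin{theorem}\label{thm:positive}
If $\chi(\cF)\ge3$, then $\dhom(\cF)>0$.
\end{theorem}

Together with Theorem~\ref{thm:families} and the Erd\H{o}s--Stone theorem, this shows that the thresholds of finite families of connected graphs with $\chi(\cF)=3$ are exactly the limsup-computable numbers in $(0,1/2]$.

\subsection{Ideas and difficulties}

Following the scheme of~\cite{GHL}, our extremal graphs consist of a small gadget and large reservoirs. The gadget is the space-time diagram of a Turing machine that prints a hypergraph $Q$. Some of its vertices represent the vertices of $Q$, and those that form an edge of $Q$ may have only boundedly many common neighbors in one reservoir. The best possible minimum degree is then governed by the fractional chromatic number of $Q$, which the machine can choose.

\paragraph{Families.}
Forbidding subgraphs cannot force any part of the gadget to be present. We therefore arrange that all incomplete diagrams map to one fixed graph, whereas a complete diagram cannot be compressed. The family $\cF$ consists of all small connected graphs that occur neither in an intended source nor in an intended target. A local-to-global lemma shows that dense $\cF$-free graphs do have the intended form.

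\paragraph{Single graphs.}
An $h$-vertex graph $H$ that encodes a machine is large, and $K_{h-1}$ is always an $H$-free target. So the extremal graphs need chromatic number at least $h$. We obtain this by taking many parts, each of which adds at least four to the chromatic number but uses only two vertices of $H$. A selector gadget lets one graph $H$ enforce all the local rules at once.

\paragraph{Organization.}
Section~\ref{sec:prelim} contains general tools, and Section~\ref{sec:tab} constructs the diagrams. Theorems~\ref{thm:families}, \ref{thm:single} and~\ref{thm:positive} are proved in Sections~\ref{sec:fam}, \ref{sec:single} and~\ref{sec:pos}. Open problems appear in Section~\ref{sec:end}.

\section{Preliminaries}\label{sec:prelim}

We write $G\to\Gamma$ if there is a homomorphism, $\vee$ for the join, and $K_p(L)$ for the complete $p$-partite graph with parts of size $L$. Subgraphs and embeddings need not be induced. A \emph{labeled graph} has a label on each vertex, and maps between labeled graphs preserve labels. A graph, labeled or not, is \emph{$k$-locally in} a class if each of its connected subgraphs on at most $k$ vertices embeds in a member of the class.

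\subsection{Classical results}

We use supersaturation~\cite{ESsat}: for fixed $p$ and $L$, an $n$-vertex graph with $\Omega(n^p)$ copies of $K_p$ has $\Omega(n^{pL})$ copies of $K_p(L)$. We use Erd\H{o}s's theorem~\cite{Erd} that girth and chromatic number can be large simultaneously. We also need a standard form of stability.

\begin{lemma}\label{lem:stab}
Fix $H$ with $\chi(H)\le q+1$ and fix $\gamma>\frac{3q-4}{3q-1}$. Every $H$-free graph on $n$ vertices with minimum degree at least $\gamma n$ has disjoint sets $V_1,\dots,V_q$, covering all but $o(n)$ vertices, such that each vertex of $V_j$ has $o(n)$ neighbors in $V_j$.
\end{lemma}

\begin{proof}
By supersaturation and the removal lemma, deleting $o(n^2)$ edges destroys all copies of $K_{q+1}$. After we discard $o(n)$ vertices, each remaining vertex has lost $o(n)$ edges. What remains is $q$-partite by the Andr\'asfai--Erd\H{o}s--S\'os theorem~\cite{AES}.
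\end{proof}

\subsection{Two useful lemmas}

For $x\in\mathbb Z_N$, \emph{arc $x$} is $\{x,\dots,x+\ell-1\}$. Let $Q_b(N,\ell)$ be the hypergraph on $\mathbb Z_N$ whose edges are the $b$-sets whose arcs cover $\mathbb Z_N$. The next lemma is Frankl's circle lemma~\cite{Fra}.

\begin{lemma}\label{lem:arcs}
If $N\le b\ell$ and $b\le N-\ell$, then independent sets of $Q_b(N,\ell)$ have size at most $N-\ell$.
\end{lemma}

\begin{proof}
Let $I$ be independent. We may assume $0\in I$ and $|I|\ge b$, so no set of at most $b$ arcs from $I$ covers $\mathbb Z_N$. Split $\{1,\dots,N-1\}$ into its $\ell$ residue classes modulo $\ell$. Each has at most $\lceil N/\ell\rceil\le b$ elements. A class of size $\lceil N/\ell\rceil$ gives a cover, and a smaller class gives a cover together with $0$. So $I$ misses an element of every class.
\end{proof}

The second lemma is a sparse version of the random linking of cliques in~\cite[Section~3]{GHL}.

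\begin{lemma}\label{lem:link}
Let $F_1,\dots,F_q$ be $C_4$-free and let $M\ge1$. There is a $C_4$-free graph $L$, with a partition into sets $L_j$ inducing disjoint unions of copies of $F_j$, such that $L\to\Gamma$ and $|\Gamma|\le M$ imply $F_1\vee\dots\vee F_q\to\Gamma$.
\end{lemma}

\begin{proof}
Take $m$ copies of each $F_j$, with $m$ large. Link each pair of copies with different indices, with probability $m^{-0.9}$, by one uniformly random edge. The expected number of cycles of at most four linked copies is $O(m^{0.4})$. Delete a link from each such cycle; the result is $C_4$-free.

Put $\beta=M^{-\max|F_j|}$. By Chernoff's inequality and a union bound over $2^{O(m)}$ choices, with high probability any two sets of $\beta m$ copies with different indices have $\Omega(m^{1.1})$ links in every pair of positions. Some of these survive the deletion. Given $L\to\Gamma$, choose for each $j$ a set of $\beta m$ copies of $F_j$ that are mapped identically. These $q$ maps form a homomorphism from the join.
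\end{proof}

\section{Computations as labeled graphs}\label{sec:tab}

Fix $b\ge2$ and a computable sequence of $b$-uniform hypergraphs $Q_1,Q_2,\dots$, where $V(Q_i)=[N_i]$ and $N_i\to\infty$.

\paragraph{The machine.}
Fix a program that on input $i$ writes $N_i$ in unary and lists $E(Q_i)$. Let $t_i\ge N_i$ be its running time, and put $w_i=2^i3^{t_i}\ge2^{N_i}$. Consider a deterministic Turing machine that starts at the left end of a blank tape of $w$ cells with marked ends. It tests whether $w=w_i$ for some $i$, by factoring $w$ and simulating the program; with a large enough alphabet, this fits on the tape. If the test fails, it runs forever. If $w=w_i$, it \emph{prints} each edge of $Q_i$ and then halts. To print an edge, it enters a special state while exactly the cells of that edge carry the symbol $*$ and the head is on another cell.

\paragraph{The tableaux.}
As in the Cook--Levin theorem, arrange the run on width $w_i$ in a rectangular grid graph, with one row per configuration and time running upwards. Label each \emph{cell} by its symbol, the state of the head if the head is there, its two coordinates modulo $3$, and flags recording the sides of the rectangle on which it lies. For each row add a \emph{row port}, adjacent to all cells of that row, and add \emph{column ports} likewise. Ports carry one of two further labels. Call the resulting labeled graph $A_i$. Only finitely many labels occur in all the $A_i$, and adjacent vertices have different labels.

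A \emph{conflict tree} consists of a row port, one adjacent cell in the printing state, $b$ adjacent cells with symbol $*$, and a column port attached to each of these $b$ cells. The $b$ column ports are its \emph{roots}. A \emph{conflict} in a labeled graph is the root set of a copy of a conflict tree. The conflicts of $A_i$ are precisely the edges of $Q_i$, placed on the first $N_i$ column ports.

\paragraph{The targets.}
The labels determine the \emph{direction} from a cell to a neighbor: left, right, down, up, row or column. The \emph{required} directions of a cell label are row and column, together with left and down unless the corresponding flag is set. A label is \emph{final} if it has both the top and the right flag.

The labeled graph $D$ has one row port, one column port, and cells $(\lambda,d)$ with label $\lambda$. Here $d$ is a required direction of $\lambda$ or, if $\lambda$ is not final, the symbol $\top$. Two vertices are adjacent if their labels are adjacent in some $A_i$, with one exception: $(\lambda,d)$ is not adjacent to a port or a $\top$-cell lying in direction $d$. For $m\ge0$, obtain $D_m$ from $D$ by adding disjoint copies of the grids of $A_1,\dots,A_m$ and joining their cells to both ports of $D$. Put $k_0=3|D|\ge6$.

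\begin{lemma}\label{lem:tab}
\begin{enumerate}[(i)]
\item $A_i\not\to D$.
\item If $A$ is $k_0$-locally in $\{A_j\}$ and contains no $A_i$ with $i>m$, then $A\to D_m$.
\item If $A$ is $k_0$-locally in $\{A_j\}\cup\{D_j\}$ and $A_i\to A$, then $|A|\ge w_i$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) By induction on the sum of the coordinates, each cell of $A_i$ would map to a $\top$-cell. This is impossible for the final cell.

(ii) By the local assumption, a cell of $A$ has at most one neighbor in each direction, and none beyond a flagged side. Define the \emph{founded} cells inductively: a cell is founded if in every required direction it has a neighbor that is a port or a founded cell.

\begin{claim}
Every founded final cell $u$ lies in a copy of some $A_i$.
\end{claim}

\begin{poc}
Moving left or down from a founded cell leads to a founded cell, and this process terminates. The two moves commute when both are possible, since otherwise we get a five-vertex path that embeds in no $A_j$. Vertical moves preserve the left and right flags, and horizontal moves preserve the top and bottom flags. So the cells reached from $u$ form a rectangular array with correct flags. They are distinct, because the position of a cell is given by the numbers of left and down moves possible from it.

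The bottom flags force the first row to be the initial configuration. Every window of height two and width at most three occurs in some $A_j$, so each row is the successor of the one below. The head is in the halting state exactly in the top row. Hence the array is the grid of some $A_i$.

Horizontally adjacent cells share their row port, and vertically adjacent cells share their column port; otherwise a four-vertex path would not embed. Finally, if two rows or two columns shared a port, then two cells would share both ports, and this $4$-cycle would not embed.
\end{poc}

A cell in a copy of some $A_i$ has all its neighbors in that copy. Map such cells to the grid of $A_i$ in $D_m$, and map all ports to the ports of $D$. Map any other cell with label $\lambda$ to $(\lambda,\top)$ if it is founded, and otherwise to $(\lambda,d)$ for a required direction $d$ in which the definition fails. By the claim this map is well defined, and it preserves edges.

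(iii) Let $X\subseteq A$ be the image of the grid of $A_i$. Each $A_j$ maps to $D_j$ injectively on cells. Hence every connected subgraph of $A$ on at most $k_0$ vertices maps to some $D_j$ injectively on cells. Note that a connected set of cells of $D_j$ lies in $D$ or in one grid.

If $|X|\le|D|$, apply this to the whole image of $A_i$, after keeping only one row port and one column port for each cell. By the induction in (i), $X$ is not mapped into $D$, so it embeds in a grid. If $|X|>|D|$, then every connected subgraph of $X$ on $|D|+1$ vertices embeds in a grid. In both cases, no cell has two left neighbors or two down neighbors in $X$. So if two cells of $A_i$ have the same image, then so do their left neighbors, and the left flag shows that the two cells lie in the same column. Thus $|X|\ge w_i$.
\end{proof}

\section{Proof of Theorem~\ref{thm:families}}\label{sec:fam}

\subsection{Every threshold is limsup-computable}

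If $\delta(G)/|G|$ is close to $1$, then $G$ contains a large clique. Hence $\dhom(\cF)<1$.

List the finite $\cF$-free graphs as $\Gamma_1,\Gamma_2,\dots$. Let $a_{j,t}$ be the maximum of $\delta(G)/|G|$ over $\cF$-free $G$ with $|G|\le t$ and $G\not\to\Gamma_j$, or $0$ if there is none. Then $\dhom(\cF)=\inf_j\sup_t a_{j,t}$. The numbers $b_{j,t}=\min_{i\le j}a_{i,t}$ are computable and increase with $t$ to a limit $b_j$, and $b_j\to\dhom(\cF)$.

Enumerate the pairs $(j,\lfloor jb_{j,t}\rfloor/j)$ without repetition. Each $j$ appears at least once and at most $j+1$ times, and the largest value paired with it lies in $[b_j-1/j,b_j]$. So the second coordinates have upper limit $\dhom(\cF)$.

\subsection{Encoding labels}

For the converse, note that $\dhom(K_2)=0$. Also $\dhom(K_r(2))=\frac{r-2}{r-1}$: this is its chromatic threshold~\cite{ABGKM}, and by the Erd\H{o}s--Stone theorem only finitely many $K_r(2)$-free graphs exceed any larger density. So put $q=r-1\ge2$, and let $\alpha\in(\frac{q-2}{q-1},\frac{q-1}{q})$ be limsup-computable. Clipping the sequence to a small rational interval around $\alpha$, we may write
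\begin{equation}\label{eq:alpha}
\alpha=\limsup_i\Bigl(1-\frac1{q-\theta_i}\Bigr),\qquad \theta_i=\frac{\ell_i}{N_i}\in\Bigl[\frac1b,1-\frac1b\Bigr],
\end{equation}
for a fixed integer $b$ and computable integers $\ell_i$ and $N_i\ge ib^2$. Apply Section~\ref{sec:tab} to $Q_i=Q_b(N_i,\ell_i)$.

Fix a large even $\nu$. Give each label $\lambda$ its own graph $R_\lambda=C_a\vee C_{\nu-a}$, with $a$ odd and $5\le a\le\nu/2$. These graphs are $K_5$-free, pairwise nonisomorphic and $6$-critical: they are $6$-chromatic and all proper subgraphs are $5$-colorable. A copy of $R_\lambda$ is called a \emph{marker} with label $\lambda$.

Let $A$ be a labeled graph in which adjacent labels differ. To form $\Phi(A)$, replace each vertex by a marker with its label, choose one vertex in each marker, and replace each edge by a path of length $5$ between the chosen vertices. To form $\Psi(A)\supseteq\Phi(A)$, use such a path for \emph{every} pair of vertices in adjacent markers. Then add a $K_5$, called the \emph{hub}, and join one vertex $z$ of it to every marker vertex by a path of length $3$.

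Conversely, for any graph $J$, let $\mathsf A(J)$ be the labeled graph whose vertices are the markers in $J$, two being adjacent if they have different labels and distance at most $5$. Put $k_1=k_0\nu+4k_0^2$.

\begin{lemma}\label{lem:encode}
\begin{enumerate}[(i)]
\item Every homomorphism $R_\lambda\to\Psi(A)$ is an isomorphism onto the marker of a vertex with label $\lambda$. Hence $\mathsf A(\Phi(A))=\mathsf A(\Psi(A))=A$.
\item If $J$ is $k_1$-locally in $\{\Psi(B):B\in\mathcal B\}$, then $\mathsf A(J)$ is $k_0$-locally in $\mathcal B$, and $\Phi(A)\to J$ implies $A\to\mathsf A(J)$.
\item If $J$ is $k_1$-locally in $\{\Phi(A_i)\}$, then distinct markers of $J$ have distance at least $5$, and $\mathsf A(J)\to B$ implies $J\to\Psi(B)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) The image contains a $6$-critical subgraph. This subgraph is connected and has minimum degree at least $5$, so it lies in, and hence equals, the marker of a vertex. All markers have $\nu$ vertices, so the map is an isomorphism onto that marker.

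(ii) A connected subgraph of $\mathsf A(J)$ on at most $k_0$ vertices is witnessed by a connected subgraph of $J$ on at most $k_1$ vertices. Embed the witness and use (i). Similarly, (i) shows that a homomorphism $\Phi(A)\to J$ sends markers to markers with the same label, and it does not increase distances.

(iii) Embed one or two markers together with a short path and a few further edges, and use (i). This gives the following facts. Markers are disjoint and induced. Vertices at distance $1$ to $4$ from a marker have degree at most $2$. If a path leaves a marker and first meets a marker again within nine steps, then it does so after exactly five steps, at a marker with a different label. Call such paths \emph{links}; their interiors are disjoint.

Map the markers according to $\mathsf A(J)\to B$, and map the links to the corresponding paths of $\Psi(B)$. Now delete the interiors of the links. The vertices at distance $1$ to $3$ from the markers form disjoint paths leading away from them. Send these along the paths to $z$.

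It remains to $5$-color the vertices at distance at least $4$, given that those at distance $3$ have color $z$. Those at distance $4$ have degree at most $2$ and can be colored last. If the others were not $5$-colorable, they would contain a $6$-critical graph $J'$. If $|J'|\le\nu$, then $J'$ embeds in a marker and so is a marker, which is impossible. Otherwise, embed a connected set of $\nu+1$ vertices of $J'$ together with three neighbors of each. The $\nu+1$ vertices must all land in one marker, which is again impossible.
\end{proof}

\subsection{The family and a local-to-global lemma}

Call a partition $V_1,\dots,V_q$ of a graph $G$ \emph{admissible} if:
\begin{enumerate}[({A}1)]
\item $G[V_1]$ is $k_1$-locally in $\{\Phi(A_i)\}$;
\item for $j\ge2$, the components of $G[V_j]$ have at most five vertices;
\item any $b$ vertices, one from each marker in a conflict of $\mathsf A(G[V_1])$, have at most five common neighbors in $V_2$.
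\end{enumerate}
Let $\cS$ be the class of graphs with an admissible partition. It is closed under subgraphs and disjoint unions. A partition that is not admissible already fails on a set of boundedly many vertices, which we call a \emph{witness}.

Put $s=\nu+1$. Every part of an admissible partition is $K_{2,s}$-free. Each class of a $K_p(qs)$ has $s$ vertices in one part, so
\begin{equation}\label{eq:spread}
\text{every copy of $K_p(qs)$ has $s$ vertices in each of $p$ different parts.}
\end{equation}

Let $K=K_{5(q-1)}$, and let $\cT$ be the class of subgraphs of the graphs $K\vee\Psi(D_m)$. Since $\Psi(D_m)$ is $K_{2,s}$-free, these are $K_{u,u}$-free for $u=s+5q$. For a large constant $C$, define
\[
\cF=\{\text{connected graphs on at most $C$ vertices that are not in }\cS\cup\cT\}.
\]
All $q$-colorable graphs lie in $\cS$, and $K_{q+1}(qu)\in\cF$ by \eqref{eq:spread}. Hence $\chi(\cF)=r$.

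\begin{lemma}\label{lem:global}
If $C$ is large enough, then every sufficiently large $\cF$-free graph $G$ with $\delta(G)\ge\alpha|G|$ lies in $\cS$.
\end{lemma}

\begin{proof}
Let $n=|G|$, and suppose that $G\notin\cS$. It suffices to find a subgraph outside $\cS$ whose order is bounded independently of $C$ and $n$. Indeed, some component of it is then outside $\cS$. By the K\H{o}v\'ari--S\'os--Tur\'an theorem, we can add a $K_{u,u}$ with one side in the neighborhood of a vertex of that component, and this gives a member of $\cF$.

Put $4\eta=1-(q-1)(1-\alpha)>0$. Any $q-1$ vertices have at least $4\eta n$ common neighbors. Choosing cliques greedily and using supersaturation, we get for every vertex $v$ and fixed $L$:
\begin{equation}\label{eq:rich}
N(v)\text{ minus any $3\eta n$ vertices contains }\Omega(n^{(q-1)L})\text{ copies of }K_{q-1}(L).
\end{equation}
Given a set $S$, call $v\notin S$ \emph{good} if $N(v)\cap S$ contains $K_{q-1}(qs)$. By \eqref{eq:rich} and random sampling, there is a set $S$ of bounded size for which all but $\eta n$ vertices are good. We view partitions as maps to $[q]$.

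\begin{claim}
For every $\pi:S\to[q]$ there is a bounded set $W_\pi\supseteq S$ such that no admissible partition of $G[W_\pi]$ extends $\pi$.
\end{claim}

\begin{poc}
We may assume that $\pi$ is admissible. We will define a default partition $p$ of $V(G)$ that extends $\pi$. For good $v$, use \eqref{eq:spread} to choose $p(v)$ so that $v$ has at least $s$ neighbors in $\pi^{-1}(j)$ for all $j\ne p(v)$. In any admissible extension of $\pi$ to a subset of $V(G)$, at most $t_0=\binom{|S|}{s}$ good vertices deviate from $p$. This is because a deviating vertex shares its part with $s$ of its neighbors in $S$, and two such vertices cannot use the same $s$-set.

Let $P_j$ be the set of good vertices with default $j$. Suppose that some vertex has fewer than $\eta n$ neighbors in each of two sets $P_j$. By \eqref{eq:rich}, the union of the other $q-2$ sets contains $K_{q-1}(qs+t_0)$. By \eqref{eq:spread}, this copy together with $S$ serves as $W_\pi$. Otherwise, for each remaining vertex $v\notin S$, choose $p(v)$ so that $v$ has at least $\eta n$ neighbors in $P_j$ for all $j\ne p(v)$.

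Put $t_1=\lceil2/\eta\rceil$ and $t=t_0+qt_1$. Build a tree of partitions of $V(G)$, of depth $t$ and with root $p$. At each node $f$ choose a witness $X_f$, which exists because $G\notin\cS$. The children of $f$ are obtained by changing the value of $f$ at one vertex of $X_f$. Let $W$ be the union of all these witnesses. Obtain $W_\pi$ from $S\cup W$ by adding, for each pair in $W$ and each $j$, a set of $s+t_0$ common neighbors in $P_j$ if there is one.

Suppose that $g$ is admissible on $W_\pi$ and extends $\pi$. Consider the vertices of $W$ that are not good and have $g(v)=j\ne p(v)$. Among any $t_1$ of them, two have $\Omega(n)$ common neighbors in $P_j$, and these would give a $K_{2,s}$ in part $j$. So $g$ and $p$ differ on at most $t$ vertices of $W$. But $g$ differs from each node $f$ somewhere on $X_f$, so at depth less than $t$ we can pass to a child with one disagreement fewer on $W$. We reach a node $f$ that agrees with $g$ on $X_f$, a contradiction.
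\end{poc}

The union of the sets $W_\pi$ induces a bounded subgraph outside $\cS$.
\end{proof}

\subsection{The threshold of $\cF$}

\paragraph{The upper bound.}
Let $G$ be $\cF$-free, with $n$ vertices and minimum degree $\delta\ge(\alpha+\eps)n$. Members of $\cF$ are connected, so the finitely many small $G$ can be added to the target as separate components. Thus we may assume that $G$ has an admissible partition. By Lemma~\ref{lem:encode}(ii), $A=\mathsf A(G[V_1])$ is $k_0$-locally in $\{A_j\}$.

Suppose that $A$ contains $A_i$, and write $N=N_i$. Then $n\ge2^N$. Choose a vertex from the marker of each of the first $N$ column ports. These vertices have disjoint neighborhoods in $V_1$. By (A3) and Lemma~\ref{lem:arcs}, all but $5N^b$ vertices of $V_2$ are adjacent to at most $(1-\theta_i)N$ of them. Also $|V_j|\le n-\delta+4$ for $j\ge2$, by (A2). Averaging the degrees of the chosen vertices gives
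\[
\delta\le\frac nN+5N^b+(q-1-\theta_i)(n-\delta+4).
\]
So $\delta/n\le1-1/(q-\theta_i)+o(1)$ as $i\to\infty$. By \eqref{eq:alpha}, we have $i\le m$ for some $m=m(\eps)$. Lemmas~\ref{lem:tab}(ii) and~\ref{lem:encode}(iii) now give $G[V_1]\to\Psi(D_m)$. Hence $G\to K\vee\Psi(D_m)$, and this target is $\cF$-free.

\paragraph{The lower bound.}
Fix $i$, and let $m$ be large. Let $V_1$ consist of $\Phi(A_i)$ and $(N_i-\ell_i)m$ isolated vertices. For $j\ge2$, let $V_j$ consist of a $K_5$ and $N_im$ isolated vertices. Split the isolated vertices of $V_2$ into equal blocks indexed by $\mathbb Z_{N_i}$. Add all edges between different parts, except that for $x\in[N_i]$ the marker of column port $x$ is not joined to the blocks in arc $x$.

This partition is admissible, so the resulting graph $G_i$ is $\cF$-free. Every vertex has at most $N_im+O_i(1)$ non-neighbors, so $\delta(G_i)/|G_i|\ge1-1/(q-\theta_i)-o(1)$ as $m\to\infty$. By \eqref{eq:alpha}, it remains to show that a fixed $\cF$-free graph $\Gamma$ receives $G_i$ for only finitely many $i$.

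Since $G_i\supseteq K\vee\Phi(A_i)$, the graph $\Gamma$ contains $K\vee J$ for some $J$ with $\Phi(A_i)\to J$. Let $P\subseteq J$ be connected with $|P|\le k_1$. Then $K\vee P\in\cS\cup\cT$. Observe that $K\vee P$ still contains a copy of $P$ after the deletion of any $|K|$ vertices.
\begin{itemize}
\item If $K\vee P\in\cT$, it follows that $P$ embeds in some $\Psi(D_j)$.
\item If $K\vee P$ has an admissible partition, then at most four vertices of $K$ lie in the first part, and at most five lie in each other part. So every other part meets $K$, is connected, and has at most five vertices. Thus the first part contains $P$, and $P$ embeds in some $\Phi(A_j)$.
\end{itemize}
By Lemmas~\ref{lem:encode}(ii) and~\ref{lem:tab}(iii), $\Gamma$ contains at least $w_i$ markers. This bounds $i$ and completes the proof of Theorem~\ref{thm:families}.\qed

\section{Proof of Theorem~\ref{thm:single}}\label{sec:single}

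Put $b=\lfloor1/\theta\rfloor+1$. Take computable rationals $\rho_i\downarrow\theta$ with $\rho_i<1/4$, and a positive rational $\eps_0<\theta/10$. Put $\eps_i=\eps_0/i$ and $\theta_i=\rho_i+\eps_i$, and write $\theta_i=\ell_i/N_i$ with $N_i\ge16/\eps_i^2$. Apply Section~\ref{sec:tab} to $Q_i=Q_b(N_i,\ell_i)$.

Twice we use a standard list-coloring device. A clique on all the colors, the \emph{palette}, imposes a list on a vertex if we join the vertex to the colors outside the list. A \emph{forbidding path} $v\,p\,p'\,v'$, in which $p$ and $p'$ have lists $\{d,z\}$ and $\{d',z\}$ with $z\notin\{d,d'\}$, prevents $(v,v')$ from being colored $(d,d')$. Every other coloring of $(v,v')$ that avoids $z$ extends to the path.

\subsection{From tableaux to colorings}

\begin{lemma}\label{lem:color}
There are an integer $T\ge4$, graphs $Y,F_1,F_2,\dots$, a finite set $\cP\ni C_4$ of connected graphs, and a finite set $\cR$ of connected graphs with $b$ roots, such that no member of $\cP\cup\cR$ is a star and the following hold.
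\begin{enumerate}[(i)]
\item $F_i$ is $\cP$-free and $\chi(F_i)>T$. The graph $Y$ is $(\cP\cup\cR)$-free and $\chi(Y)\ge T$.
\item $F_i$ has disjoint vertex sets $S_1,\dots,S_{N_i}$ such that, for each copy in $F_i$ of a member of $\cR$, there is an edge $e\in Q_i$ with one root in each $S_x$, $x\in e$.
\item If $J$ is $\cP$-free and $\chi(J)>T$, then for some $i$ we have $|J|\ge2^{N_i}$, and $Q_i$ can be placed on $N_i$ vertices of $J$ so that every edge is the root set of a copy of a member of $\cR$.
\end{enumerate}
\end{lemma}

\begin{proof}
\emph{Step 1: labeled graphs.} Use the $T=|D|+1$ colors $V(D)\cup\{0\}$. The graph $Z_i$ has a palette and has $V(A_i)$ as its \emph{main} vertices. The list of a main vertex is the set of vertices of $D$ with the same label. For each edge $vv'$ of $A_i$, and each pair $(d,d')$ from their lists that is a non-edge of $D$, add a forbidding path with $z=0$. Label palette vertices by their colors, and label $p,p'$ by $(d,d')$ and $(d',d)$. By Lemma~\ref{lem:tab}(i), $\chi(Z_i)>T$.

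Let $Z$ be $2k_0^2$-locally in $\{Z_i\}$. Define $\mathsf B(Z)$ on its main vertices by joining the ends of each forbidding path. Then $\mathsf B(Z)$ is $k_0$-locally in $\{A_i\}$. If $\mathsf B(Z)\to D$, then $Z$ is $T$-colorable. Indeed, color palette vertices by their labels and main vertices by the homomorphism. The remaining vertices lie on internally disjoint forbidding paths or fragments of them, and can be colored from their lists. So Lemma~\ref{lem:tab}(ii) with $m=0$ gives:
\begin{equation}\label{eq:B}
\text{if $\chi(Z)>T$, then $\mathsf B(Z)$ contains some $A_i$.}
\end{equation}

\emph{Step 2: removing the labels.} Go through the ordered pairs $e$ of distinct labels. For each, choose a $T$-colorable graph $X_e$ of girth at least $g_e$, with two vertices $x,y$ that get the same color in every $T$-coloring. Here $g_e\ge5$ exceeds the orders of all earlier choices. Such a graph exists: delete an edge from a $(T+1)$-critical graph of large girth. Take $X_e$ connected and with as few edges as possible. Then $X_e$ has minimum degree at least $T-1\ge3$. It is also $2$-connected, since a cut vertex separating $x$ from $y$ would be forced to have the color of $x$.

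Form $\Theta(Z)$ by replacing each edge $vv'$, with labels $\lambda\ne\lambda'$, by a \emph{gadget}. This consists of two \emph{halves}, namely $X_{(\lambda,\lambda')}$ with $x=v$ and $X_{(\lambda',\lambda)}$ with $x=v'$, and an edge between their two vertices $y$. We call $v,v'$ the \emph{terminals}. A $T$-coloring of the terminals extends to the gadget exactly when their colors differ. By minimality, it always extends to a proper subgraph of the gadget.

Every copy of $X_e$ in $\Theta(Z)$ is one of the halves of type $e$. To see this, suppose that the copy uses a non-terminal vertex of a half. Its part in that half has at most one vertex of degree less than $2$, so it contains a cycle. By the choice of the girths, the half has type $e$. So the copy uses no edge between halves. Being $2$-connected, it lies in one half and equals it. Consequently, every copy of a gadget in $\Theta(Z)$ is one of the gadgets of the construction, with the same types of halves.

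Put $F_i=\Theta(Z_i)$, and let $Y$ be $\Theta$ of the palette. For a large constant $k_2$, let $\cP$ consist of the connected graphs on at most $k_2$ vertices that embed in no $F_i$. It contains $C_4$. It contains no star, as the $F_i$ have unbounded degrees. Let $\cR$ consist of the graphs $\Theta(Z)$, where $Z$ is a conflict tree with every edge replaced by a forbidding path (without palette). Let $S_x$ be the union of the halves containing column port $x$. Then (i) and (ii) follow from the last two paragraphs.

For (iii), we may assume that $J$ is $(T+1)$-critical. Let $\Delta$ exceed the order of every gadget. Start from an edge of $J$. In each of $\Delta$ rounds, add at every present vertex all its edges, or $\Delta$ of them if it has more. Embed the resulting subgraph in some $F_i$. One end of the starting edge goes to the interior of a gadget. Let $I$ be the set of vertices reachable from this end through vertices sent to that interior. They have degree less than $\Delta$, so all their edges in $J$ were included. If these edges formed a proper subgraph of the gadget, then a $T$-coloring of $J-I$ would extend to $J$.

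So every edge of $J$ lies in a gadget whose interior vertices have no other edges. By criticality, both terminals do have other edges. Embedding unions of boundedly many gadgets, with a further edge at each terminal, shows that gadgets meet only in terminals and that their types label the terminals consistently. It also shows that $J=\Theta(Z)$ with $Z$ $2k_0^2$-locally in $\{Z_i\}$. Since $\chi(Z)>T$, statement (iii) follows from \eqref{eq:B}.
\end{proof}

\subsection{The forbidden graph}

List $\cP\cup\cR$ as disjoint graphs $P_1,\dots,P_k$, called \emph{patterns}. Put $p=\max|P_a|$ and $c=10p+k+5$. For each $a\in[k]$ and $d\in\{2,\dots,c\}$, add \emph{connectors} of type $(a,d)$: one adjacent to each pair of vertices of $P_a$ and, if $P_a\in\cR$, one adjacent to all its roots. Let $O$ be the set of pattern vertices and connectors.

Define $f_a:O\to[c]$ as follows. All of $P_a$ gets color $1$, and connectors of type $(a,d)$ get color $d$. Each other pattern is colored injectively from $[p]$, in a way independent of $a$, and its connectors get color $c$. The monochromatic edges of $f_a$ are exactly those of $P_a$.

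\begin{claim}\label{claim:selector}
There is a graph $W$, with $O$ as an independent set, such that:
\begin{enumerate}[(i)]
\item each $f_a$ extends to a proper $c$-coloring of $W$ in which every vertex has at most three neighbors of each color;
\item every proper $c$-coloring of $W$ minus the pattern vertices agrees with some $f_a$ on the connectors, up to a permutation of the colors;
\item every vertex has at most one neighbor in $O$.
\end{enumerate}
\end{claim}

\begin{poc}
Take the edgeless set $O$, a palette $K_c$, and a selector vertex with list $[k]$. For all $a\in[k]$, $v\in O$ and $d\ne f_a(v)$, use a forbidding path to exclude the colors $(a,d)$ on the selector and $v$. Choose its color $z$ outside $[k]\cup\{d\}$ and outside the at most two values $f_{a'}(v)$. The restrictions to $O$ of the $c$-colorings of this graph are exactly the $f_a$, up to permutation.

Now replace each vertex $v$ by copies $v=v_0,v_1,\dots,v_{\deg v}$. Join every two consecutive copies to a new $K_{c-1}$, and give one old edge to each $v_t$ with $t\ge1$. The copies of a vertex must have equal colors, and (i)--(iii) follow.
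\end{poc}

Let $q=r-1$ be large. Add to $W$ the edges inside $O$ defined above, and take the join with $K_{q-c}$. Then replace every vertex except the pattern vertices by a \emph{cluster} of two nonadjacent twins. The result has the form $H_0\vee K_{q-c}(2)$, where $H_0$ does not depend on $q$. Finally, attach leaves to one vertex $v^*$ of $H_0$ until there are $h=qT+1$ vertices. This is the graph $H$.

Each $f_a$ extends to a $q$-coloring of $H$ whose monochromatic edges are those of $P_a$. Take $P_a=C_4$, and give two opposite vertices a new color. This shows that
\begin{equation}\label{eq:two}
H\subseteq\overline{K_2}\vee K_q(h).
\end{equation}
The $H$-free graphs constructed next contain $K_q(h)$, so $\chi(H)=q+1=r$.

\subsection{The lower bound}

Fix $i$ and $M$. Apply Lemma~\ref{lem:link} to $F_i,Y,\dots,Y$, and call the vertices of the resulting graph $L$ \emph{light}. For large $m$, add $(N_i-\ell_i)m$ \emph{heavy} vertices to the first part and $N_im$ heavy vertices to each other part. Split those in the second part into equal blocks indexed by $\mathbb Z_{N_i}$. Join each heavy vertex to all vertices in other parts, except that copies of $S_x$ are not joined to the blocks in arc $x$. The resulting graph $G$ has $\delta(G)/|G|\ge1-1/(q-\theta_i)-o(1)$ as $m\to\infty$.

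\begin{claim}
$G$ is $H$-free.
\end{claim}

\begin{poc}
Suppose that $H\subseteq G$. Color each cluster by the part of one of its vertices, choosing a heavy vertex if possible. Since $L$ is $C_4$-free, two adjacent clusters cannot both be entirely light. Heavy vertices have no neighbors in their own part, so this coloring of the clusters is proper. By Claim~\ref{claim:selector}(ii), there are a pattern $P_a$ and a color $\kappa$ with the following property. Every pair of vertices of $P_a$, and its root set if it has one, is joined to a cluster of each color other than $\kappa$.

Suppose that $x\in P_a$ lies in a part $\kappa'\ne\kappa$. For any other $y\in P_a$, take a cluster of color $\kappa'$ joined to both $x$ and $y$. Then $x$ and the whole cluster are light. So $y$ is heavy, as $L$ is $C_4$-free. The same argument applied to $y$ shows that $y$ lies in part $\kappa$. Hence $P_a-x$ has no edges and $P_a$ is a star, a contradiction.

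So $P_a$ lies in one part and, being connected, in one copy of $F_i$ or $Y$. By Lemma~\ref{lem:color}(i), we have $P_a\in\cR$ and $\kappa=1$. The roots are light, so a cluster of color $2$ joined to them contains a heavy vertex of the second part. This contradicts Lemma~\ref{lem:color}(ii), because the arcs of an edge of $Q_i$ cover $\mathbb Z_{N_i}$.
\end{poc}

If $G\to\Gamma$ and $|\Gamma|\le M$, then $\Gamma\supseteq J_1\vee\dots\vee J_q$ with $\chi(J_1)>T$ and all $\chi(J_j)\ge T$. Some vertex of $J_2$ has at least $T-1$ neighbors in $J_2$, and hence at least $qT=h-1$ neighbors in $\Gamma$. Embed $H_0$ using one vertex from each of $|H_0|$ factors, with $v^*$ at this vertex. Every factor contains a three-vertex path, and the join of two such paths contains $K_3(2)$. As $q$ is large, the unused factors therefore contain $K_{q-c}(2)$. Finally, $v^*$ has enough neighbors for the leaves. So $H\subseteq\Gamma$.

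Since $M$ is arbitrary and $\theta_i\to\theta$, we obtain $\dhom(H)\ge1-1/(q-\theta)$.

\subsection{The upper bound}

Fix $0<\sigma<\theta$, and let $G$ be $H$-free with $n$ vertices and $\delta(G)\ge(1-\frac1{q-\sigma})n$. We show that $\chi(G)\le qT$ for large $n$. Then $G\to K_{h-1}$, which suffices because $H$ is connected.

Let $\mu(X)=(q-\sigma)|X|/n$ be the \emph{measure} of a vertex set. The non-neighbors of any vertex have measure at most $1$. Take $V_1,\dots,V_q$ from Lemma~\ref{lem:stab}. Up to errors $o(1)$, we have $\mu(V_j)=1-\sigma_j$ with $\sigma_j\ge0$ and $\sum\sigma_j=\sigma$. Write $\mu_j(v)=\mu(N(v)\cap V_j)$. Then
\begin{equation}\label{eq:miss}
\text{the non-neighbors of $v$ outside $V_j$ have measure at most }\sigma_j+\mu_j(v)+o(1).
\end{equation}
Call $v$ \emph{exceptional} if $\mu_j(v)\ge1/10$ for all $j$.

\begin{claim}
There are fewer than $400$ exceptional vertices.
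\end{claim}

\begin{poc}
Choose $y_j\in V_j$ uniformly and independently. By \eqref{eq:miss}, they fail to form a clique with probability at most $2\sigma+o(1)$. An exceptional vertex misses fractions $m_j\le0.91$ of the sets $V_j$, with $\sum m_j\le1.02$. Since $1-m\ge10^{-2m}$ on $[0,0.91]$, it is adjacent to all the $y_j$ with probability at least $1/200$. Among $400$ such events, two occur together with probability at least $1/\binom{400}{2}>10^{-5}$. The common neighborhood of the two corresponding vertices then has $\Omega(n^q)$ copies of $K_q$. By supersaturation and \eqref{eq:two}, $G$ contains $H$.
\end{poc}

We partition $V(G)$ into classes $U_j\supseteq V_j$. Put $v$ in $U_j$ if $\mu_j(v)<1/4$; there is at most one such $j$. The remaining vertices are exceptional. Put them in distinct classes that contain no other exceptional vertex, which is possible as $q$ is large. By \eqref{eq:miss},
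\begin{equation}\label{eq:pair}
\mu(N(x)\cap N(y)\cap V_{j'})\ge1/8\qquad\text{for all }x,y\in U_j\text{ and }j'\ne j.
\end{equation}

\begin{claim}\label{claim:embed}
Each $G[U_j]$ is $\cP$-free. If $G[U_j]$ contains a member of $\cR$ whose roots all have $\mu_j\le\theta/10$, then for some $j'\ne j$ the roots have at most one common neighbor in $V_{j'}$.
\end{claim}

\begin{poc}
Suppose that a copy of $P_a$ violates the claim. We extend it to a copy of $H$, following the $q$-coloring given by $f_a$. Assign color $1$ to $V_j$. There are at most $10p$ other sets $V_{j'}$ in which the common neighborhood of the copy misses measure more than $1/10$. Assign these to colors in $\{2,\dots,c\}$, and assign the other sets arbitrarily.

If $P_a\in\cR$, then by \eqref{eq:miss} the roots together miss measure at most $b(\sigma+\theta/10)+o(1)<1.2$ outside $V_j$. So they miss more than $0.6$ in at most one other set. If there is such a set, first embed the root connector of its color on two common neighbors of the roots.

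Now embed the rest one vertex at a time, each into the set of its color. The order is: $K_{q-c}(2)$, the other patterns, the connectors, the other clusters, and the leaves. The neighbors of the current vertex in $P_a$ leave candidates of measure at least $1/8$, by \eqref{eq:pair}, Claim~\ref{claim:selector}(iii) and the choices above. Apart from these, it has at most six earlier neighbors in each other set $V_{j'}$. By \eqref{eq:miss}, they exclude measure at most $6\sigma+o(1)$ in total. So the embedding succeeds, a contradiction.
\end{poc}

Suppose that $\chi(G[U_j])>T$. Lemma~\ref{lem:color}(iii) places some $Q_i$ on $N=N_i\le\log_2n$ vertices of $U_j$. As $G[U_j]$ is $C_4$-free, these vertices have at most $|V_j|+N^2$ neighbors in $V_j$, counted with multiplicity. So all but $8/\eps_i\le\eps_iN/2$ of them have $\mu_j\le\eps_i/4$. Call those vertices \emph{tame}.

Choose $y_{j'}\in V_{j'}$ uniformly for each $j'\ne j$, and let $I$ be the set of tame vertices adjacent to all of them. By Claim~\ref{claim:embed}, the probability that $I$ contains an edge of $Q_i$ is $O(N^b/n)=o(1)$. Hence $\mathbb E|I|\le(1-\theta_i+o(1))N$ by Lemma~\ref{lem:arcs}.

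On the other hand, $\mu(V_{j'})\ge1-\sigma+\sigma_j-o(1)$. So by \eqref{eq:miss}, a tame vertex lies outside $I$ with probability at most
\[
\frac{\sigma_j+\eps_i/4}{1-\sigma+\sigma_j}+o(1)\le\sigma+\frac{\eps_i}2+o(1).
\]
Thus $\mathbb E|I|\ge(1-\sigma-\eps_i-o(1))N$. All error terms are uniform in $i$. It follows that $\sigma\ge\theta_i-\eps_i-o(1)\ge\theta-o(1)$, which is false for large $n$. Hence every class is $T$-colorable, and Theorem~\ref{thm:single} follows.\qed

\section{Proof of Theorem~\ref{thm:positive}}\label{sec:pos}

The passage from a finite obstruction to dense graphs follows~\cite{BSTW,WWX}. The obstruction comes from the selective hypergraphs of Ne\v{s}et\v{r}il and R\"odl~\cite{NR}.

Let $H\in\cF$ have the largest odd girth $g$, and put $h=|H|$. We first find an $h$-uniform hypergraph with no cycle of length at most $g$, such that every partition of its vertices has an edge that lies inside one class or meets $h$ classes.

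In any partition of $[m]$, either some class has size at least $m/h^2$, or a random $h$-set meets $h$ classes with probability at least $1/2$. So $\Omega(m^h)$ sets are suitable. Keep each $h$-set with probability $m^{1-h+1/(2g)}$. By Chernoff's inequality, with high probability each of the at most $m^m$ partitions has $\Omega(m^{1+1/(2g)})$ suitable edges. The expected number of short cycles is $O(\sqrt m)$, so we may delete an edge from each.

Place a copy of $H$ on every edge to obtain a graph $B$. It has odd girth $g$. The fibers of a homomorphism from $B$ are independent, so the homomorphism is injective on some copy of $H$.

Given $M$, take a graph $X$ with girth greater than $g$ and $\chi(X)>M^{|B|}$. Form the categorical product $B\times X$. For each $v\in B$, add a new $K_{t,t}$ and join one of its sides to $\{v\}\times V(X)$. As $t\to\infty$, the resulting graph $G$ has $\delta(G)/|G|\to1/(2|B|)$.

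An odd cycle inside $B\times X$ is longer than $g$, by the girth of $X$. Any other odd cycle projects to an odd closed walk in $B$ with pendant paths attached, and at least two of its steps are outside $B$. So it is longer than $g$ as well, and $G$ is $\cF$-free.

If $\varphi:G\to\Gamma$ and $|\Gamma|\le M$, then $\varphi(\cdot,x)=\varphi(\cdot,x')$ for some edge $xx'$ of $X$. This common map is a homomorphism $B\to\Gamma$, so $H\subseteq\Gamma$. Hence $\dhom(\cF)\ge1/(2|B|)$.\qed

\section{Concluding remarks}\label{sec:end}

We have not determined the spectrum for single graphs. In Theorem~\ref{thm:single}, the chromatic number grows with the size of the program for $\theta$, and the resulting thresholds are all limits of increasing computable sequences. We do not know whether either feature is necessary.

\begin{problem}
Is every limsup-computable number in $(0,1/2]$ the homomorphism threshold of a $3$-chromatic graph? In particular, does some $3$-chromatic graph have an irrational threshold?
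\end{problem}

For families of connected graphs with $\chi(\cF)=r\ge4$, Theorem~\ref{thm:families} does not decide whether the endpoint $(r-3)/(r-2)$ is attained. The exact value of $\dhom(C_5)$ also remains open.

\end{document}
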